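\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=3cm]{geometry}

\makeatletter
\renewcommand\section{\@startsection {section}{1}{\z@}%
 {-3.5ex \@plus -1ex \@minus -.2ex}{2.3ex \@plus.2ex}%
 {\center \normalfont\large\bfseries}}
\makeatother

\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\lN}{\mathsf{L}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cqd}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\it Proof.~~}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A noncommutative Carleson--Hunt theorem below $L_2$}
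\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fourier series of an operator-valued function in a noncommutative $L_p$-space converges bilaterally almost uniformly whenever $3/2<p<\infty$. The maximal partial sum is of weak type $(p,p)$ in this range, and of strong type for $p>5/3$. The passage below $L_2$ rests on a decomposition of Davis type into a column part, a row part and a remainder.
\end{abstract}

\section*{Introduction}

Most inequalities of classical martingale theory now have noncommutative counterparts. The Burkholder--Gundy inequalities were obtained in \cite{px}, Doob's inequality in \cite{ju}, the Burkholder inequalities in \cite{jx}, and Davis' decomposition in \cite{pe} and \cite{jm}. This theory has a feature with no classical analogue: below $L_2$, a martingale must be split into column, row and diagonal parts before it can be estimated. As for pointwise convergence, Doob's inequality was followed by maximal theorems for ergodic averages \cite{jx-erg}, for Fej\'er and Bochner--Riesz means \cite{cxy,hww}, and recently for polynomial averages \cite{hlrw}. The present paper deals with the partial sums of Fourier series.

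Let us recall the classical statement. For $f\in L_p(\mathbb T)$ put $S_nf(z)=\sum_{|j|\le n}\hat f(j)z^j$. Carleson \cite{ca} for $p=2$ and Hunt \cite{hu} for $1<p<\infty$ showed that
$$\big\|\sup_n|S_nf|\big\|_p\le C_p\|f\|_p\qquad\text{and}\qquad S_nf\to f\ \text{ almost everywhere.}$$
Suppose now that $f$ takes its values in a noncommutative $L_p$-space. Hyt\"onen and Lacey \cite{hl} proved that $S_nf(z)$ converges in the norm of that space for almost every $z$. This treats the values as vectors in a Banach space. The noncommutative problem asks instead for a single operator dominating all the $S_nf$, and for uniform convergence after compression by a projection whose complement has small trace.

Our main result (Theorem \ref{th:main}) gives this convergence, together with the weak type maximal inequality, for every $p>3/2$. It also gives
$$\big\|{\sup_n}^+S_nf\big\|_p\le C_p\|f\|_p\qquad\text{for } 5/3<p<\infty .$$
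The point of the paper is the range $p<2$. Larger exponents are included because the proof covers them on the way. We do not decide what happens for $p\le3/2$.

The problem reduces to a trilinear version of the triangular truncation. We cut its symbol into Whitney cubes and sum the contributions by means of conditioned square functions. For $p>2$ the resulting series converges absolutely. For $p<2$ it does not (Remark \ref{rk:abs}), so cancellation between scales has to be used. We split each term into three pieces, in formal analogy with the decomposition $\mathcal H_1=\mathsf h_1^c+\mathsf h_1^r+\mathsf h_1^d$ of \cite{pe,jm}. Two pieces are paraproducts with an auxiliary martingale, acting on the left and on the right, and they become small after a summation by parts. The third has small square functions as it stands.

Our trilinear form is an operator version of the triangular Hilbert transform, whose relation with Carleson's operator is discussed in \cite{ktz}. The scalar triangular Hilbert transform was recently bounded on $L^3\times L^3$ in \cite{oa}. To our understanding, the idea of combining telescoping matrix energies with a trace inequality belongs to that work. Section 3 is in the same spirit, and we claim no novelty for this idea. We also use Cuculescu's projections \cite{cu}, and the resolvent telescoping of Section 4 is akin to the proofs of the $\mathcal H_1$--$\mathcal{BMO}$ and $\mathsf h_1$--$\mathsf{bmo}$ dualities in \cite{px,pe}.

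Section 1 collects notation and a few trace inequalities. In Section 2 we state the main theorem and deduce it from the trilinear estimate. Section 3 contains the square function estimates, and Section 4 the decomposition which takes us below $L_2$.

\section{Preliminaries}

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We write $\|x\|$ for the operator norm, $\|x\|_p$ for the norm of $L_p(\M)$, $\mu_t(x)$ for the singular numbers \cite{fk}, and $\rk x$ for the trace of the support of $|x|$. The conjugate index of $p$ is $p'$. Constants implied by $\lesssim$ depend at most on the exponents and on the width $L$ introduced in Section 3.

A sequence $x_n$ converges to $x$ \emph{bilaterally almost uniformly} if for each $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|e(x_n-x)e\|\to0$. The norm $\|\sup_n^+x_n\|_p$ is the infimum of $\|a\|_{2p}\sup_n\|y_n\|\,\|b\|_{2p}$ over the factorizations $x_n=ay_nb$. By duality (\cite{ju}, \cite[Section 2]{jx-erg}), for $1<p<\infty$ it is the least $C$ such that
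\begin{equation}\label{dual}
\Big|\sum_j\tau(x_{n_j}u_jv_j)\Big|\le C\Big\|\Big(\sum_ju_ju_j^*\Big)^{1/2}\Big\|_{2p'}\Big\|\Big(\sum_jv_j^*v_j\Big)^{1/2}\Big\|_{2p'}
\end{equation}
for all finite families $(n_j,u_j,v_j)$.

A \emph{resolution} is a family $P=(P_a)_{a\in\mathbb R}$ of orthogonal projections with sum $1$, finitely many of which are nonzero. We set $P_E=\sum_{a\in E}P_a$. Let $\D_k$ be the set of dyadic intervals $[i2^{-k},(i+1)2^{-k})$, called the cells of generation $k$. The parent of a cell $I$ is $\hat I$, and its sibling is $I'$. Put
$$\E_kx=\sum_{I\in\D_k}P_IxP_I,\qquad d_k=\E_k-\E_{k+1}\qquad(k\ge0).$$
These are the conditional expectations and the martingale differences of a decreasing filtration, which is eventually constant. Note that $\E_kx\le2\E_{k+1}x$ for $x\ge0$. An increasing sequence of projections $(q_k)_{k\geq 0}$ with $\E_kq_k=q_k$ is called \emph{admissible}. We always write $p_k=q_{k+1}-q_k$.

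In the rest of this section $\tau$ is finite, but not normalized, and all operators are bounded. If $x_J\ge0$ is additive in the interval $J$, then $\sum_{J\in\D_l}\|\E_kx_J\|_2^2$ decreases in both $k$ and $l$. By telescoping,
\begin{equation}\label{qv}
\sum_k\sum_{J\in\D_k}\|d_kx_J\|_2^2\le\|x_{\mathbb R}\|_2^2,\qquad\sum_k\sum_{J\in\D_{k+1}}\|d_kx_J\|_2^2\le\|x_{\mathbb R}\|_2^2 .
\end{equation}
If $y\geq 0$, and either $0\le x\le y$ or $x=qyq$ for a projection $q$, then
\begin{equation}\label{ext}
\|y\|_2^2-\|x\|_2^2\le2\|y\|\,\tau(y-x).
\end{equation}
The next lemma is Cuculescu's construction \cite{cu}.

\begin{lemma}\label{cuc}
Let $x_k=\E_kx_k\ge0$ be eventually equal to $x_\infty$, and let $\lambda>0$. There is an admissible sequence with $q_kx_kq_k\le\lambda$ and
$$\lambda\,\tau(1-q_0)\le\tau(x_\infty)+\sum_k\tau\big(q_{k+1}(\E_{k+1}x_k-x_{k+1})\big).$$
\end{lemma}

\pf For large $k$ let $q_k=1_{[0,\lambda]}(x_\infty)$, so that $\lambda\tau(1-q_k)\le\tau(x_\infty)-\tau(q_kx_k)$. Going down, let $q_k=q_{k+1}1_{[0,\lambda]}(q_{k+1}x_kq_{k+1})$. Then $\lambda\tau(p_k)\le\tau(q_{k+1}x_k)-\tau(q_kx_k)$. Add these inequalities. \cqd

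Such projections will be used through the following \emph{peeling} procedure. Suppose that for each $M\ge M_0$ we have a projection $q(M)$ with $\tau(1-q(M))\le M/2$. If $G$ is a contraction of rank at most $N\ge M_0$, then $(1-q(N))G$ is a contraction of rank at most $N/2$. Iterating, we get
\begin{equation}\label{peel}
G=G_*+\sum_MG_M,\qquad G_M=q(M)G_M,\quad\rk G_M\le M,\quad\rk G_*\le M_0,
\end{equation}
where all terms are contractions and $M\ge M_0$ runs through $N,N/2,N/4,\dots$

Let $\varphi(t)=t/(1+t)$, which is operator monotone. For $x,y\ge0$ and arbitrary $A,B$ set
$$\ell(x)=\tau\log(1+x),\qquad\Gamma(x,y)=\ell(x)+\ell(y)-\ell(x+y),\qquad\gamma(A,B)=\tau\big(\varphi(A^*A)\varphi(BB^*)\big).$$
Thus $\gamma(A,B)$ increases with $A^*A$ and with $BB^*$. We have $\gamma(A,B)\le\|AB\|_2^2$, and $\|AB\|_2^2\le4\gamma(A,B)$ if $A$ and $B$ are contractions.

\begin{lemma}\label{ld}
Let $x,y,w\ge0$ and let $q$ be a projection.
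\begin{enumerate}[\rm(i)]
\item $\ell(x+y+w)+\ell(w)\le\ell(x+w)+\ell(y+w)$, and $\ell(qxq)\le\ell(x)\le\tau(x)$.
\item $\ell(y)\le\ell(x)+\tau((1+x)^{-1}(y-x))$. In particular $\ell(y)\le\ell(\E_ky)$.
\item $\tau(\varphi(x)\varphi(y))\le\Gamma(x,y)$.
\item $\gamma(A+D,B)\le2\gamma(A,B)+2\|D\|_2^2$, and likewise in the second variable.
\end{enumerate}
\end{lemma}

\pf The difference $\ell(x+w)-\ell(w)=\int_0^1\tau(x(1+w+tx)^{-1})\,dt$ decreases in $w$, and $\ell(qxq)=\ell(x^{1/2}qx^{1/2})$. This gives (i), while (ii) is the concavity of $\ell$. By multiplicativity of the Fuglede--Kadison determinant \cite{fuk} and by (ii),
$$\ell(x+y)-\ell(x)=\ell\big(y-y^{1/2}\varphi(x)y^{1/2}\big)\le\ell(y)-\tau(\varphi(x)\varphi(y)).$$
Finally, let $h=\varphi(BB^*)^{1/2}$. Then $\gamma(A,B)$ is the minimum of $\|Av\|_2^2+\|h-v\|_2^2$, attained at the contraction $v=(1+A^*A)^{-1}h$. Testing the formula for $A+D$ on this $v$ gives (iv). \cqd

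\begin{lemma}\label{two}
Let $x,y\ge0$, and put $a=\varphi(x)$, $b=\varphi(y)$, $c=\varphi(x+y)$.
\begin{enumerate}[\rm(i)]
\item $\|(1-a)(1-b)-(1-c)\|_2^2\le\tau(ab)$.
\item If $\Phi$ is a positive map on $\M$, with trace adjoint $\Phi^*$, and $\Phi^*\Phi(1)\le\kappa$, then
$$\|\Phi(a)\|_2^2+\|\Phi(b)\|_2^2\le\|\Phi(c)\|_2^2+6\kappa\,\tau(ab).$$
\end{enumerate}
\end{lemma}

\pf In $M_3(\M)$ let $p$ and $q$ be the range projections of the columns $(x^{1/2},1,0)^t$ and $(y^{1/2},0,1)^t$. The $(1,1)$ entries of $p$, $q$, $pq$ and $p\vee q$ are $a$, $b$, $ab$ and $c$, and $\tau(pq)=\tau(ab)$. Then (i) follows from
$$\|p^\perp q^\perp-(p\vee q)^\perp\|_2^2=\tau(pq)-\tau(p)-\tau(q)+\tau(p\vee q)\le\tau(pq).$$
The $(1,1)$ entry of the inequality $p\vee q\ge p+p^\perp qp^\perp$ reads $c\ge a+b_1$, where $b_1=(1-a)b(1-a)$. Write $\langle s,t\rangle=\tau(\Phi(s)\Phi(t))$ and $\beta=\kappa\tau(ab)$. From $b\le2b_1+2aba$ we get $2\langle a,b_1\rangle\ge\langle a,b\rangle-2\beta$. From $b-b_1=ab+ba-aba$ we get
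$$\langle b-b_1,b\rangle\le2\|ba^{1/2}\|_2\,\|a^{1/2}\Phi^*\Phi(b)\|_2\le2(\beta\langle a,b\rangle)^{1/2}.$$
Since $\langle b_1,b_1\rangle\ge\langle b,b\rangle-2\langle b-b_1,b\rangle$, we conclude that
$$\langle c,c\rangle-\langle a,a\rangle-\langle b,b\rangle\ge\langle a,b\rangle-2\beta-4(\beta\langle a,b\rangle)^{1/2}\ge-6\beta .$$
\cqd

\section{The Carleson--Hunt theorem and the triangular truncation}

Let $\sigma$ be a weak$^*$ continuous, trace preserving action of $\mathbb T$ on a semifinite algebra $\M$. For $x\in L_p(\M)$ set
$$\hat x(j)=\int_{\mathbb T}\bar z^{\,j}\sigma_z(x)\,dz,\qquad S_nx=\sum_{|j|\le n}\hat x(j).$$
For the translation action on $L_\infty(\mathbb T)\overline\otimes\mathcal N$, these are the partial Fourier sums of a function with values in $L_p(\mathcal N)$.

\begin{theorem}\label{th:main}
Let $3/2<p<\infty$ and $x\in L_p(\M)$.
\begin{enumerate}[\rm(i)]
\item For every $\lambda>0$ there is a projection $e$ such that
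$$\sup_n\|e(S_nx)e\|\le\lambda\qquad\text{and}\qquad\tau(1-e)\le C_p\,\lambda^{-p}\|x\|_p^p .$$
\item $S_nx$ converges to $x$ bilaterally almost uniformly.
\item If $p>5/3$, then $\|\sup_n^+S_nx\|_p\le C_p\|x\|_p$.
\end{enumerate}
The constants depend only on $p$.
\end{theorem}

We derive this from an estimate for the form
$$\Lambda(F,G,H)=\sum_{a+b+c>0}\tau(P^1_aFP^2_bGP^3_cH),$$
where $P^1,P^2,P^3$ are three arbitrary resolutions. They are not assumed to commute with each other.

\begin{theorem}\label{th:tri}
Let $F,G,H$ be contractions whose ranks are, in some order, at most $r_1\le r_2\le r_3$. Then
$$|\Lambda(F,G,H)|\lesssim\min\big(r_1^{1/2}r_2^{1/2},\ r_1^{2/3}r_3^{1/3}\big)\Big(1+\log\frac{r_3}{r_1}\Big)^4 .$$
\end{theorem}

The first bound is proved in Section 3. The second, which is the one needed below $L_2$, is proved in Section 4. Write $\|G\|_{[t]}=\max(\|G\|,\|G\|_1/t)$.

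\begin{corollary}\label{cor}
\begin{enumerate}[\rm(i)]
\item Let $1<p_i<\infty$ satisfy $\sum_i1/p_i=1$ and $2/p_i-1/p_j<1$ for all $i\ne j$. Then
$|\Lambda(F,G,H)|\lesssim\|F\|_{p_1}\|G\|_{p_2}\|H\|_{p_3}$.
\item For $3/2<p<\infty$ and $t>0$, we have
$|\Lambda(F,G,H)|\lesssim t^{1/p'}\|F\|_p\|G\|_{[t]}\|H\|_{[t]}$.
\end{enumerate}
\end{corollary}

\pf Cutting $|F|$ at its singular numbers, we write $F=\sum_{n\in\mathbb Z}\mu_{2^n}(F)F_n$, where $F_n$ is a contraction of rank at most $2^{n+1}$. Note that $\sum_n2^n\mu_{2^n}(F)^p\lesssim\|F\|_p^p$.

(i) Decompose all three operators in this way. Consider a term in which the $i$-th operator has the smallest rank bound $r_1$ and the $j$-th has the largest, $r_3$. The hypotheses imply $1/p_i<2/3$ and allow us to choose $s\in(0,1)$ with $6/p_i-3<s<3/p_j$. The minimum in Theorem \ref{th:tri} is at most
$$r_2\,(r_1/r_2)^{\frac12+\frac s6}(r_3/r_2)^{\frac s3}\le r_2\,(r_1/r_2)^{1/p_i}(r_3/r_2)^{1/p_j}(r_1/r_3)^{\varepsilon}$$
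for some $\varepsilon>0$. The last factor absorbs the logarithm, and we sum by H\"older's inequality.

(ii) First let $G,H$ be contractions of rank at most $t$. Up to logarithms of $2^n/t$, the term $\Lambda(F_n,G,H)$ is $O(2^{2n/3}t^{1/3})$ for $2^n\le t$ and $O(t)$ for $2^n>t$. Since $\mu_{2^n}(F)\le2^{-n/p}\|F\|_p$, the sum is $O(t^{1/p'}\|F\|_p)$. In general, if $\|G\|_{[t]}\le1$, then $G=\sum_{n\ge0}2^{1-n}G_n$ with contractions $G_n$ of rank at most $2^nt$. The same holds for $H$, and $\sum_{n,m\geq 0}2^{-n-m}2^{\max(n,m)/p'}<\infty$. \cqd

\noindent{\it Proof of Theorem \ref{th:main}.~~}
\textbf{Step 1:} We transfer Corollary \ref{cor}. Call polynomials the elements of $\M\cap L_1(\M)$ with finitely many nonzero Fourier coefficients. They are dense in $L_p(\M)$. The map
$$T_M(x)=\sum_{a,b=1}^Me_{ab}\otimes\hat x(a-b)=\int_{\mathbb T}[\bar z^az^b]_{a,b}\otimes\sigma_z(x)\,dz$$
is unital, completely positive, and multiplies the trace by $M$. So it has norm at most $M^{1/q}$ on $L_q$, and so do its matrix amplifications. Given polynomials $x,u_j,v_j$ and integers $n_j$, let
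$$U=\sum_je_{1j}\otimes u_j,\quad V=\sum_je_{j1}\otimes v_j,\quad F=e_{11}\otimes T_M(x),\quad G=(\mathrm{id}\otimes T_M)U,\quad H=(\mathrm{id}\otimes T_M)V.$$
Let $P^1$ give the value $-a$ to $1\otimes e_{aa}\otimes1$, let $P^2$ give the value $b$ to $1\otimes e_{bb}\otimes1$, and let $P^3$ give the value $n_j+\frac12$ to $e_{jj}\otimes1\otimes1$. Then
$$\lim_{M\to\infty}M^{-1}\Lambda(F,G,H)=\sum_j\sum_{i\le n_j}\tau(\hat x(i)u_jv_j).$$
Subtract the same identity with $-n_j-1$ in place of $n_j$. Corollary \ref{cor} then yields
\begin{equation}\label{transf}
\Big|\sum_j\tau(S_{n_j}(x)u_jv_j)\Big|\lesssim
\begin{cases}\|x\|_p\|U\|_{2p'}\|V\|_{2p'}&\text{if }p>5/3,\\ t^{1/p'}\|x\|_p\|U\|_{[t]}\|V\|_{[t]}&\text{if }p>3/2.\end{cases}
\end{equation}
Indeed, the triple $(p,2p',2p')$ satisfies the hypotheses of Corollary \ref{cor}(i) exactly when $p>5/3$. Fej\'er means do not increase any of these norms, so \eqref{transf} holds for general $x,u_j,v_j$. By \eqref{dual} we obtain (iii).

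\textbf{Step 2:} For (i) we may assume $x=x^*$. Starting from $e_{-1}=1$, define
$$y_n=e_{n-1}(S_nx)e_{n-1},\qquad e_n=e_{n-1}1_{[0,\lambda]}(|y_n|),\qquad v_n=e_{n-1}-e_n,\qquad u_n=v_n\operatorname{sgn}(y_n).$$
For $0\le n\le m$, the corresponding $U$ and $V$ are partial isometries of rank $t=\tau(1-e_m)<\infty$. By \eqref{transf},
$$\lambda t\le\sum_{n\le m}\tau(S_n(x)u_nv_n)\lesssim t^{1/p'}\|x\|_p .$$
So $e=\bigwedge_ne_n$ satisfies (i).

For (ii), let $\varepsilon>0$ and choose polynomials $x_j$ with $\|x-x_j\|_p\le\varepsilon4^{-j}$. By (i) and Chebyshev's inequality there are projections $f_j$ with $\tau(1-f_j)\lesssim(\varepsilon2^{-j})^p$ which compress $x-x_j$ and all the $S_n(x-x_j)$ to norm at most $2^{-j}$. For $e=\bigwedge_{j\geq1}f_j$ we get $\tau(1-e)\lesssim\varepsilon^p$, and $\|e(S_nx-x)e\|\le2^{1-j}$ as soon as $S_nx_j=x_j$. \cqd

\section{Square function estimates}

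We begin the proof of Theorem \ref{th:tri} with some normalizations. Rescaling the trace, we take $r_1=1$, and we put $N=r_3$ and $\lN=1+\log N$.

We may assume that $\tau$ is finite. Indeed, let $f$ be the supremum of the left and right supports of $F,G,H$, and let $f_i$ be the sum over $a$ of the range projections of $P^i_af$. Then $f_i\ge f$ has finite trace and commutes with $P^i$. Compress $\M$ by $\tilde f=f_1\vee f_2\vee f_3$, replace $P_a^i$ by $P_a^if_i$, and add $\tilde f-f_i$ to one of these projections.

A small translation of $P^3$ to the left ensures that $a+b+c\neq0$ on the product of the supports, without changing $\Lambda$. The form is also invariant under a common dilation and under translations with sum zero. So we may suppose that $P^1,P^2$ are supported in $(\frac38,\frac58)$ and $P^3$ in $(-\frac98,-\frac78)$. In Section 4 we will further translate $P^1$ and $P^2$ by at most $\frac14$, compensating in $P^3$.

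The form has two symmetries: cyclic permutation, and the \emph{reflection}
$$(F,G,H;P^1,P^2,P^3)\mapsto(F^*,H^*,G^*;P^2,P^1,P^3),$$
which conjugates $\Lambda$. We write
$$F_{IJ}=P^1_IFP^2_J,\qquad G_{JK}=P^2_JGP^3_K,\qquad H_{KI}=P^3_KHP^1_I,$$
and drop the superscript of $P$ when it is clear from the context.

A \emph{cube} of generation $k$ is a triple $\Delta=(I,J,K)\in\D_k^3$. Let $s(\Delta)\in\mathbb Z+\frac12$ be $2^k$ times the sum of the midpoints of $I,J,K$. Each of the eight children of $\Delta$ has $|s-2s(\Delta)|\le\frac32$. For an integer width $L\ge2$, we call $\Delta$ \emph{$L$-critical} if $-L-1<s(\Delta)<L$, and denote by $\C_k^L$ the set of such cubes of generation $k$. Two of the three cells being given, exactly $2L+1$ choices of the third give an $L$-critical cube. Moreover,
\begin{equation}\label{nest}
\text{the parent of an $(L+1)$-critical cube is $L$-critical.}
\end{equation}
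Let $\W_k^L$ be the set of cubes of generation $k\ge1$ which are not $L$-critical but whose parent is. Let $\W^L=\bigcup_k\W_k^L$, and let $\W^L_+$ be the part where $s>0$. By \eqref{nest}, a cube of generation $k\ge1$ which is $(L+1)$-critical but not $L$-critical belongs to $\W^L$.

Each point $(a,b,c)$ of the product of the supports lies in a critical cube of generation $0$, hence in exactly one cube of $\W^L$. This cube is in $\W^L_+$ if and only if $a+b+c>0$. Thus
\begin{equation}\label{whit}
\Lambda(F,G,H)=\sum_{\Delta\in\W_+^L}\tau(F_{IJ}G_{JK}H_{KI}).
\end{equation}
In such sums $k$ always denotes the generation of $\Delta$. The next two propositions are stated for $P^2$, and hold for $P^1$ and $P^3$ by cyclic permutation.

\begin{proposition}\label{logdet}
If $(q_k)$ is admissible for $P^2$, then for all $A,B\in\M$,
$$\sum_{\Delta\in\W^L}\gamma(A_{IJ}q_k,\,q_kB_{JK})\lesssim\|A\|_2^2+\|B\|_2^2 .$$
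\end{proposition}

\pf To a cube we attach $S=A_{IJ}^*A_{IJ}$ and $T=B_{JK}B_{JK}^*$. Define
$$\Pi_k(A,B)=\sum_{\C_k^L}\big(\ell(S+T)+\ell(S)+\ell(T)\big).$$
Then $0\le\Pi_k(A,B)\lesssim\|A\|_2^2+\|B\|_2^2$. We claim that
\begin{equation}\label{step}
\sum_{\W_k^L}\gamma(A_{IJ},B_{JK})\le\Pi_k(A,B)-\Pi_{k-1}(A,B).
\end{equation}
Fix a cube of generation $k-1$. Halving $I$ and $K$ splits $S=S_0+S_1$ and $T=T_0+T_1$. Lemma \ref{ld}(i) gives $\Gamma(S_0+S_1,T)\ge\Gamma(S_0,T)+\Gamma(S_1,T)-\Gamma(S_0,S_1)$, and then
$$\sum_{i,j}\Gamma(S_i,T_j)\le\Gamma(S,T)+\Gamma(S_0,S_1)+2\Gamma(T_0,T_1).$$
Halving $J$ applies $\E_k$. By Lemma \ref{ld}(ii),
$$\Gamma(\E_kS_i,\E_kT_j)\le\Gamma(S_i,T_j)+[\ell(\E_kS_i)-\ell(S_i)]+[\ell(\E_kT_j)-\ell(T_j)],$$
and both brackets are nonnegative. Hence the sum of $\Gamma$ over the eight children is at most
$$\Gamma(S,T)+2\Big[\sum_i\ell(\E_kS_i)-\ell(S)\Big]+2\Big[\sum_j\ell(\E_kT_j)-\ell(T)\Big].$$
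Sum this over $\C^L_{k-1}$, whose children form $\C_k^L\cup\W_k^L$. Each pair of cells lies in $2L+1$ critical cubes, and $\Pi_k=\sum_{\C_k^L}(2\ell(S)+2\ell(T)-\Gamma(S,T))$. We obtain $\sum_{\W_k^L}\Gamma\le\Pi_k-\Pi_{k-1}$, and Lemma \ref{ld}(iii) gives \eqref{step}.

Since $q_{k-1}$ commutes with $P_J$ for $J\in\D_{k-1}$, Lemma \ref{ld}(i) also shows that
\begin{equation}\label{compress}
\Pi_{k-1}(Aq_{k-1},q_{k-1}B)\le\Pi_{k-1}(A,B).
\end{equation}
Apply \eqref{step} and \eqref{compress} to $(Aq_k,q_kB)$ and sum over $k$. \cqd

\begin{proposition}\label{square}
If $F,G$ are contractions of ranks at most $s,t\in[1,N]$, then
$$\sum_{\Delta\in\W^L}\|F_{IJ}G_{JK}\|_2^2\lesssim\min(s,t)\,\lN^2 .$$
\end{proposition}

\pf By symmetry let $s\le t$. For $M\ge s$ apply Lemma \ref{cuc} to $x_k=\E_k(F^*F)$ with $\lambda=2s/M$. Then $\|F_{IJ}q_k\|^2\le\lambda$ and $\tau(1-q_0)\le M/2$. If $G_M=q_0G_M$ is a contraction of rank at most $M$, Proposition \ref{logdet} gives
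$$\sum\|F_{IJ}(G_M)_{JK}\|_2^2\le4\lambda\sum\gamma\big(\lambda^{-1/2}F_{IJ}q_k,(G_M)_{JK}\big)\lesssim s+\lambda M\lesssim s .$$
For a contraction of rank at most $s$ the same holds with $q_k=1$ and $\lambda=1$. We conclude by \eqref{peel} and the triangle inequality. \cqd

From now on $\rk G\le N_G$ and $\rk H\le N_H$, with $1\le N_G,N_H\le N$. Write $\gamma_u(A,B)=\gamma(A/u,B/u)$. A family of operators $R_\Delta=P^1_IR_\Delta P_J^2$, indexed by a subset of $\W^L$, is \emph{tame} if $\|R_\Delta\|\lesssim1$ and, for all $u>0$,
$$\sum_\Delta\gamma_u\Big(\frac{R_\Delta}N,\frac{G_{JK}}{\sqrt{N_G}}\Big)\lesssim u^{-2},\qquad\sum_\Delta\gamma_u\Big(\frac{H_{KI}}{\sqrt{N_H}},\frac{R_\Delta}N\Big)\lesssim N(u^{-2}+u^{-3}).$$

\begin{proposition}\label{abs}
For a tame family,
$$\sum_\Delta|\tau(R_\Delta G_{JK}H_{KI})|\lesssim1+\lN\Big(N_H\sum_\Delta\|R_\Delta G_{JK}\|_2^2+N_G\sum_\Delta\|H_{KI}R_\Delta\|_2^2\Big)^{1/2}.$$
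\end{proposition}

\pf For $u\in2^{\mathbb Z}$ let $A_u=A1_{(u/2,u]}(|A|)$, and define $A_{\le u}$ and $A_{<u}$ by summation. Then
$$\tau(ABC)=\sum_u\tau\big(A_uB_{\le u}C_{\le u}+A_{<u}B_uC_{\le u}+A_{<u}B_{<u}C_u\big).$$
The generalized inverse $A_u^\dagger$ has norm at most $2/u$, and $A_u=A_uA_u^\dagger A_u$. Therefore
$$|\tau(A_uB_{\le u}C_{\le u})|\le\frac2u\|A_uB_{\le u}\|_2\|C_{\le u}A_u\|_2\le8u^3\gamma_u(A,B)^{1/2}\gamma_u(C,A)^{1/2}.$$
The other two terms satisfy the cyclically permuted bounds.

Take $A=R_\Delta/N$, $B=G_{JK}/\sqrt{N_G}$ and $C=H_{KI}/\sqrt{N_H}$, so that only levels $u\lesssim1$ occur. Let $\beta_1,\beta_2,\beta_3$ be the sums over $\Delta$ of $\gamma_u(C,A)$, $\gamma_u(A,B)$ and $\gamma_u(B,C)$. We have $\beta_2,\beta_3\lesssim u^{-2}$, by tameness and Proposition \ref{logdet}. By Cauchy--Schwarz, level $u$ contributes $O(u^2(\beta_1+\beta_2)^{1/2})$ to $\sum_\Delta|\tau(ABC)|$. For $u\le N^{-6}$ this is $O(\sqrt{Nu})$, and these levels add up to $O(N^{-2})$. For the remaining $O(\lN)$ levels we use
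$$\beta_1+\beta_2\le u^{-4}\sum_\Delta\big(\|CA\|_2^2+\|AB\|_2^2\big).$$
Multiplying by $N\sqrt{N_GN_H}$ gives the result. \cqd

If $\rk F\le N$, the family $(F_{IJ})$ is tame by Proposition \ref{logdet}. So \eqref{whit} and Propositions \ref{square} and \ref{abs} give $|\Lambda|\lesssim\lN^2\sqrt{N_GN_H}$. After a cyclic permutation,
\begin{equation}\label{first}
|\Lambda(F,G,H)|\lesssim\lN^2\,r_1^{1/2}r_2^{1/2},
\end{equation}
which is the first half of Theorem \ref{th:tri}.

\begin{remark}\label{rk:abs}\rm
One cannot improve \eqref{first} by taking absolute values in \eqref{whit}. In $M_N$ let $F=N^{-1}\sum_{i,j}e_{ij}$, let $G=1$, and let $H$ be the unitary Fourier matrix. Before normalization, let $P^1,P^2,P^3$ give $e_{jj}$ the values $10^{-3j}$, $j$ and $-j$. The $N^2$ nonzero terms of $\Lambda$ have modulus $N^{-3/2}$ and lie in distinct cubes of $\W_+^2$. Their absolute sum is $N^{1/2}$, although $F$ has rank one.
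\end{remark}

\section{A decomposition of Davis type}

The second half of Theorem \ref{th:tri} comes from the following statement.

\begin{proposition}\label{key}
Let $F$ be a contraction of rank at most $1$, and let $N^{2/3}\le N_G,N_H\le N$. There are a projection $q_0$ depending only on $(F,P^1,N,N_H)$ and a projection $q_0'$ depending only on $(F,P^2,N,N_G)$ such that $\tau(1-q_0)\le N_H/2$, $\tau(1-q_0')\le N_G/2$ and
$$|\Lambda(F,G,H)|\lesssim\lN^2N^{1/3}$$
for all contractions $G=q_0'G$ and $H=Hq_0$ of ranks at most $N_G$ and $N_H$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{th:tri}.~~} By cyclic permutation, $F$ has rank at most $r_1=1$. Peel $G$ on the left and $H$ on the right as in \eqref{peel}, with $M_0=N^{2/3}$. A term containing $G_*$ or $H_*$ is $O(\lN^2N^{1/3})$ by \eqref{first}. Every other term obeys the same bound by Proposition \ref{key}. There are $O(\lN^2)$ terms. \cqd

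The rest of the section proves Proposition \ref{key}. Let $\xi$ be the left support of $F$, so that $\tau(\xi)\le1$. Put $\alpha=N^{1/3}/N_H\in[N^{-2/3},1]$, and for $E\subset\mathbb R$ define
$$m(E)=\xi P_E^1\xi,\qquad\rho(E)=(\alpha+m(E))^{-1},\qquad e(E)=\varphi(m(E)/\alpha),\qquad\bar e(E)=1-e(E)=\alpha\rho(E).$$
The operator $e(E)$ increases with $E$. Roughly, it selects the directions in which $F$ has mass at least $\alpha$ on $E$. Write $\Gamma(E,E_1)=\Gamma(m(E)/\alpha,m(E_1)/\alpha)$, which dominates $\tau(e(E)e(E_1))$. Suppose that we halve a family of disjoint intervals repeatedly. The sum of $\Gamma$ over the resulting pairs of halves telescopes, and $\ell\le\tau$ gives
\begin{equation}\label{tel}
\sum\Gamma(E,E_1)\le1/\alpha .
\end{equation}

We need a version of \eqref{tel} for neighbouring intervals which are not siblings. For $Q\in\D_l$ with $l\ge0$, let $\iota(Q)$ be the maximum of $\tau(e(E)e(E_1))$ over the pairs of disjoint intervals with endpoints in $2^{-l}\mathbb Z$ which lie within distance $2^9|Q|$ of $Q$. Let $\nu(Q)\geq1$ be the number of $k\in\{0,\dots,l\}$ with $\operatorname{dist}(Q,2^{-k}\mathbb Z)\le4|Q|$.

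\begin{lemma}\label{grid}
After a translation of $P^1$ by at most $\frac14$, we have $\sum_Q\nu(Q)^2\iota(Q)\lesssim1/\alpha$.
\end{lemma}

\pf Let $g_j(x)=\Gamma([x-2^{-j},x),[x,x+2^{-j}))$. Averaging \eqref{tel} over translations of the dyadic grid gives $\sum_j2^j\int g_j\le2/\alpha$. If $x_Q$ is the left endpoint of $Q\in\D_l$, then by monotonicity of $e$,
$$\iota(Q)\le\sum_{|i|\le2^{10}}g_{l-11}(x_Q+i2^{-l}).$$
The weight $\nu$ is $1$-periodic, and the proportion of $Q\in\D_l$ with $\nu(Q)>j$ is $O(2^{-j})$. So the integral of $\sum_{Q\in\D_l}\nu(Q)^2\iota(Q)$ over translations of $P^1$ by $\omega\in[-\frac12,\frac12]$ is $O(2^l\int g_{l-11})$. Sum over $l$. \cqd

We fix such a translation and construct the auxiliary martingale. For $Q\in\D_l$, $l\in\mathbb Z$, let
$$D(Q)=[\,x_{\hat Q}-|\hat Q|,\ x_Q-|Q|\,).$$
This is the left neighbour of $\hat Q$ or its left half. As $Q$ runs through the cells containing a point $a$, the intervals $D(Q)$ are consecutive and partition $(-\infty,a)$. Also $|Q|<a-w<4|Q|$ for $w\in D(Q)$. Define
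$$z=\sum_Qz_Q,\qquad z_Q=P_Q\,\xi\,\bar e(Q)\,\bar e(D(\hat Q))\,\rho(D(Q))\,\xi P_{D(Q)},$$
and put $z_k=\E_kz$ and $z_{I_1I}=P_{I_1}zP_I$, all with respect to $P^1$. The sum is finite, and only generations $l\ge2$ contribute. We have $P_azP_w=0$ unless $a>w$.

\begin{lemma}\label{z}
\begin{enumerate}[\rm(i)]
\item $\|z\|_2^2\lesssim1/\alpha$. Moreover $\sum_k\sum\|z_{I_1I}\|_2^2\lesssim1/\alpha$, the inner sum being over the pairs of distinct cells of $\D_k$ at distance at most $50\cdot2^{-k}$.
\item $\sum_{k\ge1}\sum_{I\in\D_k}\|z_{II'}\xi\|_2^2\lesssim1$.
\end{enumerate}
\end{lemma}

\pf For any set we have $\bar e\,m\,\bar e\le\alpha e$, $\rho\,m\,\rho\le e/\alpha$ and $\rho\,m=e$. Hence both $\|z_Q\|_2$ and $\alpha^{-1/2}\|z_Q\xi\|_2$ are at most
$$\big\|e(Q)^{1/2}\,\bar e(D(\hat Q))\,e(D(Q))^{1/2}\big\|_2\le2\iota(Q)^{1/2}.$$
The rectangles $Q\times D(Q)$ are disjoint, so the $z_Q$ are orthogonal. A pair $(a,w)\in Q\times D(Q)$ is counted in the second sum of (i) for at most $\nu(Q)+6$ values of $k$. Thus (i) follows from Lemma \ref{grid}.

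In (ii) only right children $I\in\D_k$ contribute. For these, $z_{II'}$ is the sum of the $z_Q$ such that $\hat Q\subset I$ has the same left endpoint as $I$. There are two such $Q$ in each generation $l>k$, and they satisfy $\nu(Q)\ge l-k$. By Cauchy--Schwarz, $\|z_{II'}\xi\|_2^2\lesssim\sum\nu(Q)^2\|z_Q\xi\|_2^2$. Each $Q$ occurs for at most one $I$, so Lemma \ref{grid} applies again. \cqd

\begin{lemma}\label{proj}
There is a sequence $(q_k)$, admissible for $P^1$, such that $\tau(1-q_0)\le N_H/2$ and, for $I\in\D_k$,
$$\|q_kP_I\xi\|\lesssim N_H^{-1/2},\qquad\|q_kP_Iz\|\lesssim N^{-1/6},\qquad\|q_kz_{II}\xi\|\lesssim N^{1/6}N_H^{-1/2}.$$
\end{lemma}

\pf Apply Lemma \ref{cuc} with $\lambda=A/N_H$, where $A$ is a large constant, to
$$x_k=\E_k\xi+\alpha\,\E_k(zz^*)+N^{-1/3}z_k(\E_k\xi)z_k^* .$$
The three norm bounds follow from $q_kx_kq_k\le\lambda$. In particular $\|q_kz_k\|\le A^{1/2}N^{-1/6}$. We have $\tau(x_\infty)\lesssim1$ and
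$$N^{1/3}(\E_{k+1}x_k-x_{k+1})=d_kz\,(\E_{k+1}\xi)\,d_kz^*+2\operatorname{Re}\big(z_{k+1}\,d_k\xi\,d_kz^*\big).$$
By Lemma \ref{z}(ii), the traces of the first terms have bounded sum. Tested against $q_{k+1}$, the second terms add up to at most $2A^{1/2}N^{-1/6}\|\xi\|_2\|z\|_2\lesssim A^{1/2}N^{1/6}$. So $\lambda\tau(1-q_0)\lesssim1+A^{1/2}$, which is enough for $A$ large. \cqd

Applying the same construction to $(F^*,P^2,N_G)$ gives $\alpha'=N^{1/3}/N_G$, a translation of $P^2$, an operator $z'$, and projections $q_k'$ with differences $p_k'$. In particular $\|FP_Jq_k'\|\lesssim N_G^{-1/2}$ for $J\in\D_k$. Let $G=q_0'G$ and $H=Hq_0$ be as in Proposition \ref{key}. Then $G_{JK}=q_k'G_{JK}$ and $H_{KI}=H_{KI}q_k$ for cells of generation $k$.

For $J,K\in\D_k$ let $Z^L(J,K)$ be the union of the $2L+1$ cells $I$ such that $(I,J,K)$ is $L$-critical. For $\Delta=(I,J,K)\in\W_+^{18}$ put $C=Z^2(J,K)$. Let $C'$ be the corresponding set in the second variable, determined by $I$ and $K$. The five cells of $C$ lie between $17$ and $39$ places to the left of $I$. Our decomposition is
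$$F_{IJ}=F_\Delta^c+F_\Delta^r+F_\Delta^d,\qquad F^c_\Delta=P_I\,z\,P_CFP_J,\qquad F_\Delta^r=P_IFP_{C'}\,z'^*P_J ,$$
where $F^d_\Delta$ is the remainder. By \eqref{whit} it induces a splitting $\Lambda=\Lambda^c+\Lambda^r+\Lambda^d$. The reflection exchanges $\Lambda^c$ and $\Lambda^r$, so it suffices to estimate $\Lambda^c$ and $\Lambda^d$.

\begin{lemma}\label{col}
$|\Lambda^c|\lesssim\lN^2N^{1/3}$.
\end{lemma}

\pf \textbf{Step 1:} We sum by parts. The form $\Lambda^c$ is the sum of $\tau(P_azP_wFP_bGP_cH)$ over those $(a,w,b,c)$ for which $(a,b,c)$ lies in a cube of $\W_+^{18}$ at a generation where $(w,b,c)$ is still $2$-critical. Let $\Delta=(I,J,K)\in\W_k^2$ be the cube containing $(w,b,c)$. The condition then says that the cube of generation $k-1$ containing $(a,b,c)$ has $s>18$. This means $a\ge a_\Delta$, for a grid point $a_\Delta$ which lies to the right of $I$, at distance at most $50\cdot2^{-k}$. Since $\W^2$ partitions the product of the supports and $z$ is triangular,
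$$\Lambda^c=\tau(zFGH)-\sum_{\Delta\in\W^2}\tau(z_{II}F_{IJ}G_{JK}H_{KI})-\sum_{\Delta\in\W^2}\ \sum_{I<I_1<a_\Delta}\tau(z_{I_1I}F_{IJ}G_{JK}H_{KI_1}).$$
The first term is at most $\|z\|_2\lesssim N^{1/3}$. In the last sum, $\sum_K\|H_{KI_1}z_{I_1I}\|_2^2\le\|z_{I_1I}\|_2^2$. So this sum is $O(\lN\alpha^{-1/2})=O(\lN N^{1/3})$, by Cauchy--Schwarz, Proposition \ref{square} and Lemma \ref{z}(i).

It remains to apply Proposition \ref{abs} to the family
$$\Theta_\Delta=q_kz_{II}F_{IJ}q_k',\qquad\Delta\in\W^2 .$$
By Proposition \ref{square} and Lemma \ref{proj}, $N_H\sum\|\Theta_\Delta G_{JK}\|_2^2\lesssim\lN^2N^{2/3}$. We must show that the family is tame and that
\begin{equation}\label{Q3}
N_G\sum_{\Delta\in\W^2}\|H_{KI}\Theta_\Delta\|_2^2\lesssim N^{2/3}.
\end{equation}

\textbf{Step 2:} We prove \eqref{Q3}. Let
$$B_k=\sum_{\C_k^2}\|H_{KI}z_{II}F_{IJ}q_k'\|_2^2,$$
and let $\tilde B_k$ be the same sum with $q'_{k+1}$ in place of $q_k'$. Since $\|H_{KI}z_{II}\|\lesssim N^{-1/6}$, we have $B_0\lesssim N^{-1/3}$ and $\tilde B_k-B_k\lesssim N^{-1/3}\|Fp_k'\|_2^2$.

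Fix $(I,J,K)\in\C_k^2$. Put $T=H_{KI}^*H_{KI}$, $S=F_{IJ}q'_{k+1}F_{IJ}^*$ and $v=z_{II}$. Write $T=T_0+T_1$ with $T_0=\E_{k+1}T$, and similarly for $S$ and $v$. The cube contributes $\tau(TvSv^*)$ to $\tilde B_k$. Its eight children contribute $\tau(T_0v_0S_0v_0^*)$ to $B_{k+1}+\sum_{\W^2_{k+1}}\|H\Theta\|_2^2$. A product with an odd number of off-diagonal factors has trace zero. Dropping the positive term $\tau(Tv_1Sv_1^*)$, we obtain
\begin{equation}\label{errors}
\tau(T_0v_0S_0v_0^*)\le\tau(TvSv^*)+|\tau(T_1v_0S_1v_0^*)|+2|\tau(T_0v_1S_1v_0^*)|+2|\tau(T_1v_1S_0v_0^*)| .
\end{equation}
In the three error terms $v_0$ may be replaced by $q_{k+1}v_0$, whose norm is $O(N^{-1/6})$. Summing over all $k$ and all critical cubes, we claim that
$$\sum\|T_1\|_2^2\lesssim N_H,\qquad\sum\|S_1\|_2^2\lesssim\frac1{N_G},\qquad\sum\|T_0v_1\|_2^2\lesssim\frac1\alpha,\qquad\sum\|v_1S_0v_0^*q_{k+1}\|_2^2\lesssim\frac{N^{1/3}}{N_GN_H}.$$
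The first bound is \eqref{qv}. For the second, let $a_k=\sum_{J\in\D_k}\|\E_k(FP_Jq_k'F^*)\|_2^2$, and let $\tilde a_k$ be the same sum with $q'_{k+1}$. The operators involved have norm $O(1/N_G)$. Hence $a_0\lesssim1/N_G$, and $\tilde a_k-a_k\lesssim\|Fp_k'\|_2^2/N_G$ by \eqref{ext}. Generation $k$ contributes $O(\tilde a_k-a_{k+1})$ to $\sum\|S_1\|_2^2$, and the bound follows by telescoping. The third holds because $\sum_KT_0^2\le1$ and $\sum_k\|d_kz\|_2^2\leq\|z\|_2^2$. For the fourth, let $I_0,I_1$ be the left and right children of $I$. Then
$$v_1S_0v_0^*q_{k+1}=(z_{I_1I_0}FP_J)\,(q'_{k+1}P_JF^*)\,(\xi z_{I_0I_0}^*q_{k+1}).$$
We bound the last two factors in operator norm by Lemma \ref{proj}, and the first in $\ell_2(L_2)$ by Lemma \ref{z}(ii).

Now sum \eqref{errors}, use Cauchy--Schwarz, and recall that $1/\alpha=N_HN^{-1/3}$. This gives
$$\sum_{\W^2}\|H_{KI}\Theta_\Delta\|_2^2\lesssim N^{-1/3}+N^{-1/3}(N_H/N_G)^{1/2}+N^{1/6}N_G^{-1/2},$$
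which implies \eqref{Q3}.

\textbf{Step 3:} We check tameness. We have $\|\Theta_\Delta\|\lesssim1$ and $\Theta_\Delta^*\Theta_\Delta\lesssim q'_kF_{IJ}^*F_{IJ}q'_k$. So the first condition follows from Proposition \ref{logdet}. For the second, by monotonicity of $\gamma$ it suffices to prove
\begin{equation}\label{tame}
\sum_{\W^2}\gamma(H_{KI}/u,(Y_k)_{IJ})\lesssim N(u^{-2}+u^{-3}),\qquad\text{where }Y_k=u^{-1}q_kz_kF.
\end{equation}
Let $\tilde Y_k=u^{-1}q_kz_{k-1}F$. Its blocks of generation $k$ are $Y+D$, with
$$Y=(Y_k)_{IJ}=u^{-1}q_kz_{II}F_{IJ},\qquad D=u^{-1}q_kz_{II'}F_{I'J}.$$
The sum of $\|D\|_2^2$ over $k,I,J$ is at most $u^{-2}\|z\|_2^2\lesssim Nu^{-2}$. By Lemma \ref{ld}(iv) we may thus replace $Y_k$ by $\tilde Y_k$ in \eqref{tame}. Write $\Pi_k(\cdot)$ for the functional $\Pi_k(H/u,\cdot)$ of Proposition \ref{logdet}, formed with $P^1$ in the middle. By \eqref{step} and \eqref{compress}, generation $k$ contributes at most $\Pi_k(\tilde Y_k)-\Pi_{k-1}(Y_{k-1})$. Since $\Pi_k(Y_k)\lesssim Nu^{-2}$, it remains to bound from above the partial sums of $\Pi_k(\tilde Y_k)-\Pi_k(Y_k)$.

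Each cube of $\C^2_k$ gives two terms of $\Pi_k$ which depend on $Y$. They have the form $\ell(X)$, with $X=YY^*$ or $X=YY^*+u^{-2}H_{KI}^*H_{KI}$. By Lemma \ref{ld}(ii), replacing $Y$ by $Y+D$ increases such a term by at most
$$\|D\|_2^2+2\operatorname{Re}\tau(DY^*)-2\operatorname{Re}\tau(\varphi(X)DY^*),\qquad DY^*=u^{-2}q_kz_{II'}F_{I'J}F_{IJ}^*z_{II}^*q_k .$$
Every pair $(I,J)$ occurs the same number of times, so in the middle term we may first sum over $J$. This produces the factor $P_{I'}FF^*P_I$, and the total is $O(u^{-2}\|z\|_2\|FF^*\|_2)$. The last term is
$$O\big(u^{-2}\|\varphi(X)q_kz_{II'}\|_2\,\|F_{I'J}F_{IJ}^*\|_2\big).$$
For fixed $I$ we have $\sum_{J,K}\varphi(X)^2\le\sum_{J,K}X\lesssim u^{-2}$. Also $\sum_{k,I,J}\|F_{I'J}F_{IJ}^*\|_2^2\le1$ by \eqref{qv}. So the last terms add up to $O(u^{-3}\|z\|_2)$. This proves \eqref{tame}, and the lemma. \cqd

The estimate of the remainder requires one more square function. For $J,K\in\D_k$ put $y_{JK}=FG_{JK}$, and note that $\sum_{J,K\in\D_k}y_{JK}y_{JK}^*\le1$. Set
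$$\Omega(J,K)=\tau\Big(y_{JK}^*\big[e(Z^{200}(J,K))-e(Z^2(J,K))\big]y_{JK}\Big).$$

\begin{lemma}\label{light}
$\sum_{k\ge1}\sum_{J,K\in\D_k}\Omega(J,K)\lesssim\alpha^{-1/2}$.
\end{lemma}

\pf By \eqref{nest}, $Z^{L+1}(J,K)\subset Z^L(\hat J,\hat K)$. So it suffices to bound, for each fixed $L\in[2,200)$,
$$\Sigma=\sum_{k\ge1}\sum_{J,K\in\D_k}\tau\Big(y_{JK}^*\big[e(Z^L(\hat J,\hat K))-e(Z^L(J,K))\big]y_{JK}\Big).$$
In this proof $\E_k$ and $d_k$ refer to $P^2$. Let $S_Z=F^*e(Z)F$ and $T_K=GP_KG^*$, and let
$$B_k=\sum_{J,K\in\D_k}\tau\big(P_JS_{Z^L(J,K)}P_JT_K\big).$$
Then $0\le B_k\le1$, and generation $k+1$ contributes to $\Sigma$ exactly
$$B_k-B_{k+1}-\sum_{J,K\in\D_k}\tau\big(P_J\,d_kS_{Z^L(J,K)}\,d_kT_K\big).$$
Let $\Z_k$ be the set of unions of $2L+1$ consecutive cells of $\D_k$. For fixed $J$, the map $K\mapsto Z^L(J,K)$ is a bijection onto $\Z_k$. Moreover $d_kT_K=q'_{k+1}(d_kT_K)q'_{k+1}$. By Cauchy--Schwarz and \eqref{qv},
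$$\Sigma\le1+(N_GV)^{1/2},\qquad V=\sum_k\sum_{Z\in\Z_k}\|q'_{k+1}(d_kS_Z)q'_{k+1}\|_2^2 .$$
We show that $V\lesssim(\alpha N_G)^{-1}$. Put
$$a(k,i,j)=\sum_{Z\in\Z_k}\|q_j'(\E_iS_Z)q_j'\|_2^2,$$
so that $V=\sum_k[a(k,k,k+1)-a(k,k+1,k+1)]$. We have $\sum_{Z\in\Z_k}S_Z\lesssim F^*F/\alpha$ and $\|q'_{k+1}(\E_kS_Z)q'_{k+1}\|\lesssim1/N_G$. Together with \eqref{ext}, this gives
$$a(0,0,0)\lesssim(\alpha N_G)^{-1},\qquad a(k,k,k+1)-a(k,k,k)\lesssim(\alpha N_G)^{-1}\|Fp_k'\|_2^2 .$$
Since $2L+1$ is odd, each element of $\Z_{k+1}$ is one of the halves $Z_0,Z_1$ of exactly one $Z\in\Z_k$. Apply Lemma \ref{two}(ii) to $\Phi(x)=q'_{k+1}\E_{k+1}(F^*xF)q'_{k+1}$, for which $\kappa\lesssim1/N_G$. We get
$$a(k+1,k+1,k+1)-a(k,k+1,k+1)\lesssim N_G^{-1}\sum_{Z\in\Z_k}\Gamma(Z_0,Z_1).$$
The family $\Z_0$ consists of $2L+1$ partitions of the line. So by \eqref{tel} the right sides add up to $O((\alpha N_G)^{-1})$. Telescoping gives the bound on $V$. \cqd

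\begin{lemma}\label{rem}
$|\Lambda^d|\lesssim\lN^2N^{1/3}$.
\end{lemma}

\pf We apply Proposition \ref{abs} to $R_\Delta=q_kF_\Delta^dq_k'$, $\Delta\in\W_+^{18}$. By Lemma \ref{proj}, $\|R_\Delta\|\lesssim1$. By Lemma \ref{z}(i), the sum of $\|F^c_\Delta\|_2^2+\|F_\Delta^r\|_2^2$ is $O(N^{2/3})$. So the family is tame, by Lemma \ref{ld}(iv) and Proposition \ref{logdet}. In view of the reflection, it is enough to prove
\begin{equation}\label{goal}
N_H\sum_\Delta\|R_\Delta G_{JK}\|_2^2\lesssim\lN^2N^{2/3}.
\end{equation}
We have $\|q_kF^r_\Delta G_{JK}\|_2^2\lesssim N_H^{-1}\|P_{C'}z'^*G_{JK}\|_2^2$. Summing first over $K$ and using Lemma \ref{z}(i) for $z'$, we see that $F^r$ contributes $O(1/\alpha')=O(N^{2/3})$ to \eqref{goal}.

It remains to treat $q_k(F_{IJ}-F_\Delta^c)G_{JK}$. Let $Q_l\in\D_l$ be the ancestors of $I$, and put $D_l=D(Q_l)$, $e_l=e(D_l)$ and $\bar e_l=1-e_l$. For $a\in I$ and $w\in C$ we have $16<2^k(a-w)<40$. So $D_l$ can meet $C$ only if $k-5\le l\le k-3$, and it then contains at least eight cells. If $n$ is the first such index, it follows that $C\subset D:=D_n\cup D_{n+1}$. Also $I\cup D\subset Z:=Z^{200}(J,K)$. Writing $y=y_{JK}$, the definition of $z$ gives
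$$(F_{IJ}-F^c_\Delta)G_{JK}=P_I\xi\Big[1-\sum_{l=n}^{n+1}\bar e(Q_l)\,\bar e_{l-1}\,\rho(D_l)\,m(D_l\cap C)\Big]y .$$
Use the identities
$$\rho(D_l)m(D_l\cap C)=e_l-\rho(D_l)m(D_l\setminus C),\qquad1-\bar e_{n-1}e_n-\bar e_ne_{n+1}=\bar e_n\bar e_{n+1}+e_{n-1}e_n .$$
The bracket becomes $\bar e(Z)+X_1+X_2+X_3$, where
\begin{align*}
X_1&=e(Z)-e(D),\\
X_2&=\big(\bar e_n\bar e_{n+1}-\bar e(D)\big)+e_{n-1}e_n+\sum_{l=n}^{n+1}e(Q_l)\,\bar e_{l-1}e_l,\\
X_3&=\sum_{l=n}^{n+1}\bar e(Q_l)\,\bar e_{l-1}\,\rho(D_l)\,m(D_l\setminus C).
\end{align*}
Each pair $(J,K)$ occurs in boundedly many cubes $\Delta$. We estimate the four terms in turn.

Since $I\subset Z\setminus C$, the resolvent identity gives
$$\bar e(Z)m(I)\bar e(Z)\le\alpha^2\rho(Z)m(Z\setminus C)\rho(Z)\le\alpha^2\big(\rho(C)-\rho(Z)\big)=\alpha\big(e(Z)-e(C)\big).$$
Hence $\|P_I\xi\,\bar e(Z)y\|_2^2\le\alpha\,\Omega(J,K)$. By Lemma \ref{light}, this term contributes $O(N_H\alpha^{1/2})=O(N^{2/3})$ to \eqref{goal}.

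For the other three terms we use $\|q_kP_I\xi\|^2\lesssim1/N_H$. It then suffices to show that $\sum_\Delta\|X_iy\|_2^2\lesssim\lN^2/\alpha$.

First, $X_1^2\le X_1\le e(Z)-e(C)$, so Lemma \ref{light} applies to $X_1$.

Next, $X_2$ depends only on $I$ and $n$, and $\|X_2\|_2^2\lesssim\iota(I)$ by Lemma \ref{two}(i). Since $\sum_{J,K}yy^*\le1$, Lemma \ref{grid} gives $\sum_\Delta\|X_2y\|_2^2\lesssim1/\alpha$.

Finally, $\|\rho(D_l)\xi P_{D_l\setminus C}\|^2\le1/\alpha$, so that
$$\|X_3y\|_2^2\lesssim\frac1\alpha\sum_{I_1\in\D_k,\ I_1\subset Z\setminus C}\|F_{I_1J}G_{JK}\|_2^2 .$$
These cubes $(I_1,J,K)$ are $200$-critical but not $2$-critical. They therefore belong to $\bigcup_{2\le L<200}\W^L$, and Proposition \ref{square} gives the bound $\lN^2/\alpha$. This proves \eqref{goal}. \cqd

Lemmas \ref{col} and \ref{rem} prove Proposition \ref{key}. The proofs of Theorems \ref{th:tri} and \ref{th:main} are now complete.

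\begin{remark}\rm
The exponent $3/2$ comes from balancing the terms $N_H\alpha^{1/2}$ and $1/\alpha$ in the proof of Lemma \ref{rem}. We do not claim that $3/2$ or $5/3$ is optimal, and we leave open the exact range of $p$ in Theorem \ref{th:main}.
\end{remark}

\end{document}
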